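\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\XX}{\bm{X}}
\newcommand{\ZZ}{\bm{Z}}
\newcommand{\FF}{\bm{F}}
\newcommand{\xx}{\bm{x}}
\newcommand{\zz}{\bm{z}}
\newcommand{\ff}{\bm{f}}
\newcommand{\dd}{\bm{d}}
\newcommand{\uu}{\bm{u}}
\newcommand{\vv}{\bm{v}}
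\newcommand{\ww}{\bm{w}}
\newcommand{\qq}{\bm{q}}
\newcommand{\bbeta}{\bm{\beta}}
\newcommand{\one}{\bm{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\congest}{\mathrm{cong}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\cost}{\mathrm{cost}}

\title{Accelerated Directed Multi-Commodity Flows in Near-Linear Time\\
and the Query Complexity of $\ell_{1,\infty}$-Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute $(1-\eps)$-approximate concurrent and maximum $k$-commodity flows on $m$-edge directed graphs in expected time $\Ot(mk\eps^{-1})$, improving the $m^{1+o(1)}k\eps^{-1}$ bound of [Chen--Graur--Sidford, 2025]. The algorithm is a deterministic reduction to $\Ot(k\eps^{-1})$ ordinary minimum-cost flows, which answers a question of that paper, combined with the near-linear time solver of [Wice, 2026]. It also handles convex costs.

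We then determine the randomized query complexity of the underlying optimization problem, composite $\ell_{1,\infty}$-regression, up to a constant factor. We show that $O(k\eps^{-1}\log m)$ single-block queries always suffice. We also show that $\Omega(k\eps^{-1}\log(m/k))$ are necessary once $m/k\ge\poly(\eps^{-1})$, even if a query may minimize an arbitrary function over a block. The upper bound comes from a primal-dual method that doubles the penalty of one constraint at a time. The same method solves mixed packing-covering linear programs with $N$ nonzero entries and $m$ constraints in $O(N\eps^{-1}\log m)$ expected time, with no dependence on the width.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about approximating multi-commodity flows (MCFs) in directed graphs. An instance consists of a directed graph $G=(V,E)$ with $m$ edges, capacities $\uu\in\Z^E_{>0}$, and nonzero demand vectors $\dd_1,\dots,\dd_k\in\Z^V$. An MCF is a matrix $\FF\in\R^{E\times k}_{\ge0}$ whose column $\ff_i$ is the flow of commodity $i$. We write $\im(\ff_i)\in\R^V$ for the net outflows of $\ff_i$, and $\congest(\FF)=\max_e\sum_if_{ei}/u_e$ for the congestion. The two standard problems are as follows.
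\begin{itemize}
\item \textbf{Concurrent MCF}: maximize $\alpha$ subject to $\im(\ff_i)=\alpha\dd_i$ for all $i$ and $\congest(\FF)\le1$.
\item \textbf{Maximum weighted MCF}: given $\ww\in\Z^k_{\ge0}$, maximize $\sum_iw_i\beta_i$ subject to $\beta_i\ge0$ and $\im(\ff_i)=\beta_i\dd_i$ for all $i$, and $\congest(\FF)\le1$. The case $\ww=\one$ is maximum MCF.
\end{itemize}
In flow problems, $k$ and all input integers are at most $\poly(m)$ in absolute value, and $\Ot(\cdot)$ hides factors polylogarithmic in $m$.

Solving these problems to high accuracy is as hard as linear programming, already for $k=2$~\cite{DKZ22}. Fast algorithms therefore aim for a $(1-\eps)$-approximation, often by optimizing one commodity at a time. Multiplicative weights methods do so with $\Ot(k\eps^{-2})$ minimum-cost flows~\cite{Rad97,GK96,Kol26}. Sherman~\cite{She17} reached time $\Ot(mk\eps^{-1})$ for concurrent MCF on undirected graphs. Chen, Graur and Sidford~\cite{CGS25} brought the $\eps^{-1}$ rate to directed graphs, in time $m^{1+o(1)}k\eps^{-1}$.

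The factor $m^{o(1)}$ in that bound has two sources. One is the single-commodity solver~\cite{CKL22}. The other is the reduction itself, which loses a factor $\exp(O(\sqrt{\log m}\log\log m))$ in the number of solver calls. The recent near-linear time minimum-cost flow algorithm of Wice~\cite{Wic26} does not affect the second source. This leaves two incomparable bounds, $m^{1+o(1)}k\eps^{-1}$ and $\Ot(mk\eps^{-2})$.

Chen, Graur and Sidford asked whether $\Ot(k\eps^{-1})$ single-commodity optimizations suffice, and what the optimal query complexity is. We answer the first question affirmatively. We answer the second, up to a constant factor, for the regression problem to which they reduce MCF.

\subsection{Our Results}

\paragraph{Composite MCF.} We work with the general flow problem of~\cite{CGS25}.

\begin{problem}[Composite MCF]\label{prob:mcf}
We are given an MCF instance, integers $0\le R_\ell\le R_u$, and convex costs $c_{ei}$ and $v_i$. A pair $(\FF,\bbeta)$ is \emph{feasible} if $\FF\ge0$, $\bbeta\in[R_\ell,R_u]^k$ and $\im(\ff_i)=\beta_i\dd_i$ for all $i$. The goal is to minimize, over feasible pairs,
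\[
\cE(\FF,\bbeta)=\cost(\FF,\bbeta)+\congest(\FF),\quad\text{where}\quad
\cost(\FF,\bbeta)=\sum_{e,i}c_{ei}(f_{ei})+\sum_iv_i(\beta_i).
\]
\end{problem}

The costs in~\cite{CGS25} come with self-concordant barriers. We only need them to be \emph{tame} (Definition~\ref{def:tame}), which means that they can be evaluated and obey a weak continuity bound. Like that paper, we search among flows of polynomially bounded size.

\begin{theorem}[Composite MCF Algorithm]\label{thm:mcf}
Consider Problem~\ref{prob:mcf} with tame costs, and let $\eps,\delta\in[1/\poly(m),1]$. Each of the following can be computed deterministically with $\Ot(k\eps^{-1})$ calls to an exact solver for linear minimum-cost flow on $\Ot(m)$ edges, and $\Ot(mk\eps^{-1})$ additional time.
\begin{enumerate}
\item[(a)] If $\cE$ has a minimizer $(\FF^\star,\bbeta^\star)$ with congestion at most a given $R\in[1,\poly(m)]$: a feasible pair with
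$\cE(\FF,\bbeta)\le\cE(\FF^\star,\bbeta^\star)+\eps\cdot\congest(\FF^\star)+\delta$.
\item[(b)] If $(\FF^\star,\bbeta^\star)$ has least cost among the feasible pairs of congestion at most $1$: a feasible pair with
$\cost(\FF,\bbeta)\le\cost(\FF^\star,\bbeta^\star)+\delta$ and $\congest(\FF)\le1+\eps$.
\end{enumerate}
With the solver of~\cite{Wic26}, the output is always correct and the expected time is $\Ot(mk\eps^{-1})$.
\end{theorem}

Part (a) is the guarantee of the main theorem of~\cite{CGS25}, with $m^{o(1)}$ replaced by a polylogarithm. We use the preprint~\cite{Wic26} only to turn the number of solver calls into a running time.

\begin{corollary}\label{cor:mcf}
For $\eps\ge1/\poly(m)$, $(1-\eps)$-approximate concurrent MCFs and maximum weighted MCFs on directed graphs can be computed in expected time $\Ot(mk\eps^{-1})$.
\end{corollary}

\paragraph{Composite $\ell_{1,\infty}$-regression.} Query complexity is measured in the following abstraction of Problem~\ref{prob:mcf}, also from~\cite{CGS25}.

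\begin{problem}[Composite $\ell_{1,\infty}$-Regression]\label{prob:reg}
Let $\cX=\cX_1\times\dots\times\cX_k$, where each block $\cX_i\subseteq\R^m_{\ge0}$ is nonempty, compact and convex, and has a closed convex cost $\psi_i:\cX_i\to\R$. Minimize, over $\XX\in\cX$,
\[
\cE_{1,\infty}(\XX)=\psi(\XX)+\|\XX\|_{1,\infty},\quad\text{where}\quad
\psi(\XX)=\sum_i\psi_i(\xx_i),\quad\|\XX\|_{1,\infty}=\max_{e\in[m]}\sum_ix_{ei}.
\]
A \emph{query} names a block $i$, univariate convex functions $c_1,\dots,c_m$, possibly restricted to intervals, and a tolerance. It returns a point of $\cX_i$ that minimizes $\psi_i(\xx)+\sum_ec_e(x_e)$ to within the tolerance.
\end{problem}

The algorithm of~\cite{CGS25} makes $m^{o(1)}k\eps^{-1}$ queries for each guess $\rho$ of the norm of the solution.

\begin{theorem}[Upper Bound]\label{thm:reg}
Let $\rho>0$ and $\eps\in(0,1]$ be given, and let $\XX^\star\in\cX$ be any point with $\|\XX^\star\|_{1,\infty}\le\rho$. A randomized algorithm makes $O(k\eps^{-1}\log m)$ queries and outputs $\XX\in\cX$ with
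\[
\E\,\cE_{1,\infty}(\XX)\le\cE_{1,\infty}(\XX^\star)+\eps\rho.
\]
A deterministic algorithm achieves the same with $O(k\eps^{-1}\log k\log(mk))$ queries.
\end{theorem}

The randomized algorithm only uses quadratic functions on $[0,\rho]$ in its queries. Far more general queries do not help.

\begin{theorem}[Lower Bound]\label{thm:lower}
Let $k\ge2$, $0<\eps\le10^{-3}$ and $\lfloor m/k\rfloor\ge\eps^{-12}$. Consider the instances of Problem~\ref{prob:reg} with $\psi=0$, $\cX_i\subseteq[0,1]^m$ and optimal value $1$. Suppose that on each of them a randomized algorithm outputs, with probability at least $1/2$, a point $\XX\in\cX$ with $\|\XX\|_{1,\infty}\le1+\eps$. Then it makes $\Omega(k\eps^{-1}\log(m/k))$ queries in the worst case. This holds even if a query returns an exact minimizer over $\cX_i$ of any lower semicontinuous function that the algorithm chooses.
\end{theorem}

On these instances, Theorem~\ref{thm:reg} with $\rho=1$ and accuracy $\eps/2$ succeeds with probability at least $1/2$, by Markov's inequality. So if in addition $k\le m^{1-\Omega(1)}$, the randomized query complexity is $\Theta(k\eps^{-1}\log m)$.

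\paragraph{Mixed packing-covering linear programs.} Our methods also allow covering constraints. Taking one block per variable gives the next result. To our knowledge, it is the first width-independent near-linear time algorithm for mixed programs with rate $\eps^{-1}$. It improves Young's $O(N\eps^{-2}\log m)$ bound~\cite{You14}, at the price of randomization.

\begin{theorem}\label{thm:lp}
Let $\bm P$ and $\bm C$ be nonnegative matrices with $m$ rows and $N\ge m$ nonzero entries in total. Suppose that $\bm P\bm t\le\one$, $\bm C\bm t\ge\one$ has a solution $\bm t\ge0$, and let $\eps\in(0,1]$. In expected time $O(N\eps^{-1}\log m)$ we can find $\bm t\ge0$ such that, with probability at least $1-1/m$, $\bm P\bm t\le(1+\eps)\one$ and $\bm C\bm t\ge(1-\eps)\one$.
\end{theorem}

\paragraph{Open problems.} The hard blocks in Theorem~\ref{thm:lower} are general polytopes. The theorem therefore limits black-box reductions, and does not exclude a faster MCF algorithm that exploits the graph. We also do not know whether deterministic algorithms need an extra factor that grows with $k$, or what the query complexity is when $m/k$ is small.

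\subsection{Overview of Approach}

Scale each edge, or \emph{row}, to capacity $1$, and suppose that a flow $\XX^\star$ of congestion $1$ exists. Each commodity may then be confined to $[0,1]^m$, but together the commodities can still put load $k$ on a row. In~\cite{CGS25} this width is controlled by restricting an extragradient method to an $\ell_{q,p}$ ball. Optimizing over that ball becomes more expensive as it approaches the $\ell_{1,\infty}$ ball, and this trade-off causes the $m^{o(1)}$ loss. We place no constraint on the joint load. Each row sets its own costs from its own history, and the analysis is done one row at a time.

\paragraph{Penalty doubling.} Our randomized method reroutes one random commodity per step. Each row has a multiplier $y$, which sets its price, and a penalty $M$, which weights a quadratic proximal term. The logarithm of $y$ accumulates the overload of the row. When $y$ exceeds $M$, we halve $y$ and double $M$. This preserves $yM$, so the accumulated overload is $O(\log M)$. It also does not increase the potential of the row, which is roughly $y+\frac M8\sum_i(z_i-x_i^\star)^2+\frac M2$ for the current flows $z_i$. The reason is that $\sum_i(z_i-x^\star_i)^2$ is at most the load plus one, whatever $k$ is. The total potential stays $O(m)$ in expectation. Hence the overload accumulated over $K$ passes is $O(\log m)$ on every row, and the average flow has overload $O(\log m/K)$.

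\paragraph{Removing randomness.} In our cyclic method, a row sells capacity to each commodity along an increasing price curve. It keeps $k$ accounts. The $i$th holds the row's total revenue, minus the cost of buying one unit per pass at the price paid by commodity $i$. Because $\XX^\star$ exists, no row can make all of its accounts large. We choose the curves so that a soft minimum of the accounts grows exponentially in the accumulated overload. Very large loads pay a surcharge, which depends on the load already placed in the current pass.

\paragraph{The lower bound.} We split a chain of linear constraints between two blocks so that a query reveals at most one new link. Independent random directions support a chain of length $\Theta(\eps^{-1})$. To gain the factor $\log m$, we use the differences of a nonnegative martingale. Their sum has bounded $\ell_1$ norm, while their alternating sum has $\ell_1$ norm $\Omega(\log m)$. A direct sum of $k/2$ such pairs gives the factor $k$.

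\subsection{Related Work}

\paragraph{MCFs and block programs.} Rerouting a random commodity goes back to~\cite{LMP95,GK94}, and the cyclic order to Radzik~\cite{Rad97}. Kolmogorov~\cite{Kol26} extended both to mixed packing and covering constraints, with $\Ot(k\eps^{-2})$ linear queries for blocks of unit width. For Dantzig--Wolfe methods, which make linear queries, the rate $\eps^{-2}$ is optimal in a wide range~\cite{KY15}. For very many source-sink pairs, methods based on shortest paths such as~\cite{Mad10} have a better dependence on $k$.

\paragraph{Primal-dual methods.} Letting dual prices weight the primal regularizer is the idea behind area convexity~\cite{She17,JT23,CGS25}, and our doubling rule is a coarse form of that coupling. Without doubling, our randomized step resembles the Euclidean block methods of~\cite{CERS18,GXZ19}, with exponential multipliers~\cite{TB93}. Our initialization and our surcharge use the online load balancing argument of Aspnes et al.~\cite{AAF97}. Tracking wealth, as in Section~\ref{sec:det}, is in the spirit of coin betting~\cite{OP16}.

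\paragraph{Packing and covering.} For pure packing or pure covering programs, width-independent time $\Ot(N\eps^{-1})$ is due to~\cite{AO19,WRM16}. Diakonikolas and Kornowski~\cite{DK26} recently achieved it deterministically and in parallel, and proved a nearly matching lower bound on matrix-vector products. For mixed programs, the rate $\eps^{-1}$ was known with a linear dependence on the width~\cite{BSW19}.

\paragraph{Lower bounds.} Chains of hidden random directions are due to Nemirovski~\cite{Nem94}. Woodworth and Srebro~\cite{WS16} split such a chain between two functions to handle proximal oracles. Our extra logarithm rests on the classical fact that martingale differences in $\ell_1$ are not unconditional; see~\cite{Pis16}.

\subsection{Paper Organization}

Section~\ref{sec:prelim} sets up block programs and the single-commodity solver. Sections~\ref{sec:rand} and~\ref{sec:det} give the randomized and deterministic methods. Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:apps} derives the results on regression, flows and linear programs. Appendix~\ref{sec:flow} reduces convex flows to linear ones.

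\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.} A matrix $\XX\in\R^{m\times k}$ has columns $\xx_i$ and entries $x_{ei}$. The letter $e$ always denotes a row or an edge. In asymptotic bounds, logarithms are taken to be at least $1$. Graphs have no isolated vertices. We count arithmetic operations on reals, including $\exp$ and $\ln$, at unit cost. The minimum-cost flow instances that we create have integer data with $\Ot(1)$ bits.

\paragraph{Block programs.} Both of our methods address the following setting.

\begin{definition}[Block Program]
A \emph{block program} consists of blocks $\cX_i\subseteq[0,1]^m$ and costs $\psi_i$ as in Problem~\ref{prob:reg}, and a sign $\sigma_e$ for each row. The row is \emph{packing} if $\sigma_e=1$ and \emph{covering} if $\sigma_e=-1$. The loads, residuals and violation of $\XX\in\cX$ are
\[
s_e(\XX)=\sum_ix_{ei},\qquad r_e(\XX)=\sigma_e(s_e(\XX)-1),\qquad\viol(\XX)=\max\{0,\max_er_e(\XX)\}.
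\]
A point $\XX^\star\in\cX$ is \emph{admissible} if $s_e(\XX^\star)\le1$ on packing rows and $s_e(\XX^\star)=1$ on covering rows.
\end{definition}

\paragraph{Inexact answers.} Each of our queries has the form $c+c^0$, where $c$ and $c^0$ are continuous separable convex functions on $[0,1]^m$ and $c$ is twice continuously differentiable. Unless stated otherwise, $c^0=0$. An answer $\xx\in\cX_i$ is \emph{$\zeta$-accurate} if
\begin{equation}\label{eq:acc}
(\psi_i+c^0)(\xx)-(\psi_i+c^0)(\xx')+\langle\nabla c(\xx),\xx-\xx'\rangle\le\zeta\quad\text{for all }\xx'\in\cX_i.
\end{equation}

\begin{lemma}\label{lem:acc}
Let $\zeta>0$ and $H\ge\sum_e\max_{[0,1]}c_e''$. An answer with tolerance $\zeta^2/(2\zeta+2H)$ is $\zeta$-accurate.
\end{lemma}
\begin{proof}
Let $D$ be the left side of~\eqref{eq:acc} and let $\theta=\zeta/(\zeta+H)$. By convexity and Taylor's theorem, moving from $\xx$ to $\xx+\theta(\xx'-\xx)$ lowers the objective by at least $\theta D-\theta^2H/2$. This is at most the tolerance $\theta\zeta/2$. So $D\le\zeta/2+\theta H/2\le\zeta$.
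\end{proof}

\paragraph{Tame functions and single-commodity flows.}

\begin{definition}[Tame Functions]\label{def:tame}
A convex function $c$ is \emph{tame} on an interval if it can be evaluated there in $\Ot(1)$ time and $|c(x)-c(x')|\le B|x-x'|^{1/2}$ there, for a known $B=\exp(\Ot(1))$.
\end{definition}

In Theorem~\ref{thm:mcf} we ask that $v_i$ be tame on $[R_\ell,R_u]$ and that $c_{ei}$ be tame on $[0,2Ru_e]$, with $R=1$ in part (b). On such intervals the continuity bound holds for every $\exp(\Ot(1))$-Lipschitz function, and for $x\ln x$.

\begin{theorem}[Theorem 2.1 of~\cite{Wic26}]\label{thm:wice}
Consider a directed multigraph with $n$ vertices and $m$ edges, whose capacities, linear costs and demands are integers of magnitude at most $W$. A Las Vegas algorithm finds an integral minimum-cost flow, or certifies infeasibility, in expected time $O((n+m)\log^{O(1)}(n+W))$.
\end{theorem}

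The next lemma passes from linear to tame costs. We defer its proof to Appendix~\ref{sec:flow}.

\begin{lemma}\label{lem:flow}
Let $\dd$ be one of the demand vectors, and let $\rho\in[1/\poly(m),\poly(m)]$ be a power of two. Let $c_e$ be tame on $[0,\rho u_e]$ and $v$ be tame on $[R_\ell,R_u]$. Consider minimizing $v(\beta)+\sum_ec_e(f_e)$ subject to $0\le\ff\le\rho\uu$, $\im(\ff)=\beta\dd$ and $\beta\in[R_\ell,R_u]$. For any tolerance $\exp(-\Ot(1))$, we can deterministically solve this problem or report that it is infeasible, using $\Ot(1)$ linear minimum-cost flows on $\Ot(m)$ edges and $\Ot(m)$ additional time.
\end{lemma}

\section{Block Programs via Penalty Doubling}\label{sec:rand}

In this section we analyze Algorithm~\ref{alg:rand}. Its guarantee controls the cost and all residuals in one inequality.

\begin{theorem}\label{thm:rand}
Consider a block program with an admissible point $\XX^\star$. Let $\mu>0$, let $K\ge1$ be an integer, and let $\zeta=\mu m/(kK)$. Given $\zeta$-accurate answers, Algorithm~\ref{alg:rand} makes $kK$ queries and outputs $\bar\XX\in\cX$ such that, for $\eta=1/16$,
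\begin{equation}\label{eq:master}
\E\Big[K\big(\psi(\bar\XX)-\psi(\XX^\star)\big)+2\mu\sum_e\exp\big(\eta Kr_e(\bar\XX)\big)\Big]\le6\mu m.
\end{equation}
\end{theorem}

\begin{algorithm}[ht]
\caption{Randomized block method with penalty doubling}\label{alg:rand}
\For{$i=1,\dots,k$}{
$\zz_i\gets$ answer of block $i$ to the costs $c_e(x)=\mu\exp\big(\frac14\sum_{j<i}z_{ej}\big)\,x$\;}
$\ZZ^0\gets\ZZ$; \quad $T\gets k(K-1)$; \quad $y_e\gets\mu$ and $M_e\gets\mu$ for all $e$\;
\For{$t=1,\dots,T$}{
$y_e\gets y_e\exp\big(r_e(\ZZ)/(8k)\big)$ for all $e$\tcp*{drift}
$b_e\gets\frac14y_e\exp\big(r_e(\ZZ)/4\big)$ and $h_e\gets\max\{M_e/4,\,b_e/3\}$ for all $e$\;
Draw $i\in[k]$ uniformly at random\;
$\zz_i\gets$ answer of block $i$ to $c_e(x)=\sigma_eb_ex+\frac{h_e}2(x-z_{ei})^2$\tcp*{move}
$(y_e,M_e)\gets(y_e/2,\,2M_e)$ for all $e$ with $y_e>M_e$\tcp*{doubling}
$\ZZ^t\gets\ZZ$\;}
\Return $\bar\XX=\frac1K\big(\ZZ^T+\frac1k\sum_{t=0}^{T-1}\ZZ^t\big)$\;
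\end{algorithm}

Since $r_e\le k$, the drift multiplies $y_e$ by at most $\exp(1/8)$. By induction, $y_e\le M_e$ at the start of every step. We analyze the algorithm through the row potentials
\[
W_e=y_e\big(1+\exp(r_e(\ZZ)/4)\big)+\frac{M_e}8\Big(4+\sum_i(z_{ei}-x^\star_{ei})^2\Big).
\]
For $z,x\in[0,1]$ we have $(z-x)^2\le z+x$. Hence
\begin{equation}\label{eq:dist}
\sum_i(z_{ei}-x_{ei}^\star)^2\le s_e(\ZZ)+1.
\end{equation}

\subsection{Analysis of a Single Row}

Fix a row and the state at the start of a step, and drop the index $e$. Let $s$, $r$, $z_i$, $M$ and $W$ be the values at the start of the step, and let $y$ be the multiplier after the drift. Let $x_i\in[0,1]$ be this row's entry of the answer that block $i$ gives if it is drawn. Let $W^{(i)}$ be the potential at the end of the step in that case.

\begin{lemma}\label{lem:row}
Let $\ell_i=(\sigma b+h(x_i-z_i))(x_i-x_i^\star)$. Then $\sum_i(W^{(i)}-W)\le\sum_i\ell_i$.
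\end{lemma}
\begin{proof}
Write $A=\exp(r/4)$, so that $b=yA/4$. Write $\kappa=h-M/4\ge0$. We treat the three parts of the step in turn.

\emph{Drift.} The multiplier increases by $y(1-\exp(-r/(8k)))\le yr/(8k)$. So the potential increases by at most $yr(1+A)/(8k)$.

\emph{Move.} Let $\Delta_i=x_i-z_i\in[-1,1]$ and $D_i=(x_i-x_i^\star)^2-(z_i-x_i^\star)^2$. Then
\[
\ell_i=\sigma b\Delta_i+\sigma b(z_i-x_i^\star)+\tfrac h2(\Delta_i^2+D_i).
\]
The residual changes by $\sigma\Delta_i$, and $\exp(a)\le1+a+\frac23a^2$ for $|a|\le\frac14$. As $b/6\le h/2$, the potential increases by at most
\[
\sigma b\Delta_i+\tfrac h2\Delta_i^2+\tfrac M8D_i
=\ell_i-\sigma b(z_i-x_i^\star)-\tfrac\kappa2D_i
\le\ell_i-\sigma b(z_i-x_i^\star)+\tfrac\kappa2(z_i-x_i^\star)^2.
\]

\emph{Doubling.} Suppose $y>M$, and let $s'$ and $r'$ be the load and residual after the move. By~\eqref{eq:dist} and $\exp(a)\ge1+a$, the potential changes by at most
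\[
-\tfrac M2\big(2+\tfrac{r'}4\big)+\tfrac M8(s'+5)=\tfrac M8(s'-r'-3).
\]
On a packing row $s'-r'=1$. On a covering row, $y>M$ forces $r>0$. Then $s<1$, so $s'<2$ and $s'-r'=2s'-1<3$. In both cases doubling does not increase the potential.

Now sum over $i$. Admissibility gives $\sigma\sum_i(z_i-x_i^\star)\ge r$. Together with~\eqref{eq:dist}, this yields
\[
\sum_i(W^{(i)}-W-\ell_i)\le\frac{yr(1+A)}8-\frac{yAr}4+\frac\kappa2(s+1)=-\frac{yr(A-1)}8+\frac\kappa2(s+1).
\]
Since $r(A-1)\ge0$, we are done if $\kappa=0$. Otherwise $yA>3M\ge3\exp(-1/8)y$, which implies $r>2$. The row is then a packing row, and $s+1=r+2\le2r$. Moreover $\kappa=yA/12-M/4\le y(A-1)/12$, because $y\le3M$. So the last term is at most $yr(A-1)/12$, and the right side is not positive.
\end{proof}

\subsection{Initialization}

Let $\Gamma_t=\psi(\ZZ^t)-\psi(\XX^\star)+\sum_eW_e^t$, where $W_e^t$ is the potential after step $t$.

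\begin{lemma}\label{lem:init}
$\Gamma_0\le5\mu m+k\zeta$.
\end{lemma}
\begin{proof}
Fix a row of $\ZZ^0$, and write $S_i=\sum_{j\le i}z_j$ and $s=S_k$. For $a\in[0,1]$ we have $\exp(a/4)-1\le a/3$. Telescoping gives $\sum_i\exp(S_{i-1}/4)z_i\ge3\exp(s/4)-3$. Also $\sum_i\exp(S_{i-1}/4)x_i^\star\le\exp(s/4)$. Summing~\eqref{eq:acc} over the first $k$ queries, with $\xx'=\xx_i^\star$, we get
\[
\psi(\ZZ^0)-\psi(\XX^\star)+\mu\sum_e\big(2\exp(s_e/4)-3\big)\le k\zeta.
\]
On either kind of row, $\exp(r/4)\le\frac43\exp(s/4)$ and $(s+5)/8\le\frac12\exp(s/4)+\frac18$. By~\eqref{eq:dist}, $W_e^0\le\mu(2+2\exp(s_e/4))$. The lemma follows.
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Condition on the state after step $t$. By~\eqref{eq:acc}, the answer $\xx_i$ that block $i$ would give satisfies $\psi_i(\xx_i)-\psi_i(\xx_i^\star)+\sum_e\ell_{ei}\le\zeta$. By Lemma~\ref{lem:row},
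\[
\E[\Gamma_{t+1}-\Gamma_t]\le\frac1k\sum_i\Big(\psi_i(\xx_i)-\psi_i(\zz_i)+\sum_e\ell_{ei}\Big)\le\zeta-\frac1k\big(\psi(\ZZ^t)-\psi(\XX^\star)\big).
\]
Sum over $t$ and apply Lemma~\ref{lem:init}. The output is a convex combination of the $\ZZ^t$, so convexity of $\psi$ gives
\[
\E\Big[K\big(\psi(\bar\XX)-\psi(\XX^\star)\big)+\sum_eW_e^T\Big]\le5\mu m+(k+T)\zeta=6\mu m.
\]
Doubling preserves $y_eM_e$. So at the end, $y_eM_e=\mu^2\exp\big(\frac1{8k}\sum_{t<T}r_e(\ZZ^t)\big)$. Two applications of the AM--GM inequality give
\[
W_e^T\ge2y_e\exp\big(r_e(\ZZ^T)/8\big)+\frac{M_e}2\ge2\sqrt{y_eM_e\exp\big(r_e(\ZZ^T)/8\big)}=2\mu\exp\big(Kr_e(\bar\XX)/16\big).\qedhere
\]
\end{proof}

\section{Block Programs via Deterministic Cyclic Pricing}\label{sec:det}

In this section we obtain~\eqref{eq:master} deterministically, with $\eta$ smaller by a factor $O(\log k)$. Throughout, $p=\lceil\log_2(2k)\rceil$ and $\eta=1/(200(p+1))$.

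\begin{theorem}\label{thm:det}
In the setting of Theorem~\ref{thm:rand}, Algorithm~\ref{alg:det} makes $kK$ queries, and its output satisfies~\eqref{eq:master} with this $\eta$ and without the expectation. Moreover, let $\Psi\ge\psi(\XX^\star)-\min_{\cX}\psi$ and $\Gamma=5\mu m+K\Psi$. Then all univariate costs in the queries are $5\Gamma$-Lipschitz on $[0,1]$, and Lemma~\ref{lem:acc} applies with $H=k\Gamma$.
\end{theorem}

Each row keeps a vector of accounts $\ww\in\R^k_{>0}$. From it we define a soft minimum $Y$, shares $q_i$, a base price $b$ and increasing curves $g_i$:
\begin{equation}\label{eq:curves}
Y(\ww)=\Big(\sum_iw_i^{-p}\Big)^{-1/p},\quad
q_i=\frac{w_i^{-p-1}}{\sum_jw_j^{-p-1}},\quad
b=\eta\langle\qq,\ww\rangle,\quad
g_i(x)=\frac{x-q_i}{x+q_i+1/k}.
\end{equation}
The function $Y$ is increasing, concave and homogeneous of degree one, hence superadditive. Also $Y(\one)=k^{-1/p}\ge1/2$. Since $\langle\qq,\ww\rangle=\sum_iw_i^{-p}/\sum_iw_i^{-p-1}$, the power mean inequality gives
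\begin{equation}\label{eq:means}
Y(\ww)\le\min_iw_i\le\langle\qq,\ww\rangle\le k^{1/p}Y(\ww)\le2Y(\ww).
\end{equation}
The surcharge $\Phi$ and its net return $\chi$ are
\[
\Phi(s)=\max\{0,(3/2)^{s-5}-1\},\qquad\chi(s)=2\Phi(s)-\Phi(s+1).
\]
Thus $\chi(s)=0$ for $s\le4$, $\chi(s)=\frac12(3/2)^{s-5}-1$ for $s\ge5$, and $\chi\ge-1/2$ everywhere. When a row receives entries $x_1,\dots,x_k\ge0$ with sum $s$ in a pass, its profit vector $\bm\Delta$ is
\begin{equation}\label{eq:profit}
\Delta_i=\sum_j\big(\sigma+g_j(x_j)\big)x_j-\big(\sigma+g_i(x_i)\big)+\chi(s).
\end{equation}

\begin{algorithm}[ht]
\caption{Cyclic block method}\label{alg:det}
$\ww_e\gets4\mu\one$ for every row $e$\;
\For{$t=1,\dots,K$}{
Compute $b_e$ and $g_{e1},\dots,g_{ek}$ from $\ww_e$ by~\eqref{eq:curves}, for all $e$\;
\For{$i=1,\dots,k$}{
$c_e(x)\gets b_e\int_0^x(\sigma_e+g_{ei}(a))\,da$ and $c^0_e(x)\gets b_e\Phi\big(x+\sum_{j<i}x^t_{ej}\big)$ for all $e$\;
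$\xx_i^t\gets$ answer of block $i$ to $c+c^0$\;}
$\ww_e\gets\ww_e+b_e\bm\Delta_e$ for all $e$, with $\bm\Delta_e$ given by~\eqref{eq:profit}\;}
\Return $\bar\XX=\frac1K\sum_{t=1}^K\XX^t$\;
\end{algorithm}

\subsection{Analysis of a Single Row}

\begin{lemma}\label{lem:wealth}
Let $r=\sigma(s-1)$ and $\ww'=\ww+b\bm\Delta$. Then $\ww'>0$ and $Y(\ww')\ge Y(\ww)\exp(\eta r)$. If $s>17$, then also $Y(\ww')\ge\frac b5(3/2)^{s-5}$.
\end{lemma}
\begin{proof}
Abbreviate $g_i=g_i(x_i)\in[-1,1]$. Put $\bar g=\sum_iq_ig_i$ and $G=\sum_ig_i(x_i-q_i)$. Then
\[
\Delta_i=r+G+\chi(s)+\bar g-g_i.
\]
Note that $G=\sum_i(x_i-q_i)^2/(x_i+q_i+1/k)$, and the denominators sum to $s+2$. This gives the following bounds, the last by Cauchy--Schwarz:
\begin{equation}\label{eq:G}
\sum_iq_ig_i^2\le G\le s+1,\qquad G\ge\frac{r^2}{s+2}\ge s-4.
\end{equation}

\emph{Case $s\le17$.} If $s\ge4$ then $G\ge3/2$, so $\chi(s)\ge-G/2$ always holds. Let $a=r+G/2$ and $\Delta_i'=a+\bar g-g_i$. Then $-18\le\Delta'_i\le\Delta_i$, and by monotonicity it suffices to treat $\ww''=\ww+b\bm\Delta'$. By~\eqref{eq:G},
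\[
\sum_iq_i\Delta_i'=a,\qquad
\sum_iq_i(\Delta_i')^2\le a^2+G\le2r^2+\tfrac12G^2+G\le\Big(2(s+2)+\tfrac{s+1}2+1\Big)G\le48G.
\]
Put $t_i=b\Delta_i'/w_i$. By~\eqref{eq:means}, $b/w_i\le2\eta$, so $t_i\ge-36\eta$ and $\ww''>0$. For $t\ge-36\eta$ we have $(1+t)^{p+2}\ge1/2$. Taylor's theorem then gives $(1+t)^{-p}\le1-pt+p(p+1)t^2$.

The weights $\pi_i=w_i^{-p}/\sum_jw_j^{-p}=q_iw_i/\langle\qq,\ww\rangle$ satisfy $\pi_it_i=\eta q_i\Delta_i'$ and $\pi_it_i^2\le2\eta^2q_i(\Delta_i')^2$. As $2(p+1)\eta=1/100$,
\[
\Big(\frac{Y(\ww)}{Y(\ww'')}\Big)^p=\sum_i\pi_i(1+t_i)^{-p}\le1-p\eta\Big(a-\frac{48G}{100}\Big)\le1-p\eta r\le\exp(-p\eta r).
\]

\emph{Case $s>17$.} By~\eqref{eq:G}, $r+G\ge-3$. So $\Delta_i\ge\chi(s)-5\ge\frac25(3/2)^{s-5}$ for all $i$. Superadditivity gives $Y(\ww')\ge Y(\ww)+\frac b5(3/2)^{s-5}$. Next,
\[
\tfrac15(3/2)^{s-5}\ge(s-1)\exp((s-1)/400),
\]
because this holds at $s=17$ and the left side has the larger logarithmic derivative. We have $b\ge\eta Y(\ww)$, $\eta\le1/400$, and $1+x\exp(x)\ge\exp(x)$ for all $x$. Therefore $Y(\ww')\ge Y(\ww)\exp(\eta(s-1))\ge Y(\ww)\exp(\eta r)$.
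\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
For each row, fix a probability vector $\bm\lambda_e\in\R^k$ with $\lambda_{ei}\ge x^\star_{ei}$ for all $i$. On covering rows this forces equality.

Consider one pass and one row, and let $S_i=\sum_{j\le i}x_j$. Since $\Phi$ is convex and nondecreasing, $\Phi(S_{i-1}+x_i^\star)-\Phi(S_{i-1})\le x_i^\star(\Phi(s+1)-\Phi(s))$. Hence
\[
\sum_i\big(\Phi(S_i)-\Phi(S_{i-1}+x_i^\star)\big)\ge\Phi(s)-\big(\Phi(s+1)-\Phi(s)\big)=\chi(s).
\]
On packing rows $\sigma+g_i\ge0$. So on every row $\sum_i(\sigma+g_i)x_i^\star\le\sum_i(\sigma+g_i)\lambda_i$. Summing~\eqref{eq:acc} over the queries of pass $t$, with $\xx'=\xx_i^\star$, therefore gives
\[
\psi(\XX^t)-\psi(\XX^\star)+\sum_eb_e\langle\bm\Delta_e,\bm\lambda_e\rangle\le k\zeta.
\]
Here $b_e\bm\Delta_e$ is the change in $\ww_e$, and $Y(\ww_e)\le\langle\ww_e,\bm\lambda_e\rangle$. So the accounts $\ww_e^t$ after any $t\le K$ passes satisfy
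\begin{equation}\label{eq:dettotal}
\sum_{t'\le t}\big(\psi(\XX^{t'})-\psi(\XX^\star)\big)+\sum_eY(\ww_e^t)\le4\mu m+kK\zeta=5\mu m.
\end{equation}
Lemma~\ref{lem:wealth} gives $Y(\ww_e^K)\ge2\mu\exp(\eta Kr_e(\bar\XX))$. With convexity of $\psi$, this proves~\eqref{eq:master}.

It remains to bound the queries. Any partial run can be completed with exact answers, so we may argue about a complete run. By~\eqref{eq:dettotal}, $\sum_eY(\ww_e^t)\le\Gamma$ for all $t$. So $\sum_eb_e\le\Gamma/200$ in every pass. Now $|c_e'|\le2b_e$ and $c_e''\le2kb_e$, which gives the value of $H$. The slope of $c_e^0$ on $[0,1]$ is at most $\frac12b_e(3/2)^{s-4}$, where $s$ is the load of the row in that pass. This is at most $\Gamma$ if $s\le17$. If $s>17$, it is at most $4\Gamma$ by the last claim of Lemma~\ref{lem:wealth}.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. A query is now a block $i$ and a lower semicontinuous function $c:\R^m\to\R\cup\{\infty\}$. The answer is the lexicographically first minimizer of $c$ over $\cX_i$. We use only one property of this oracle: if its answer over a larger compact set lies in $\cX_i$, then that point is also its answer over $\cX_i$.

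\subsection{A Pair of Martingales}

Each coordinate of the hard instance is an independent copy of the following process.

\begin{lemma}\label{lem:mart}
Let $0<\gamma\le1/64$ and $T\ge1$. On a finite filtered probability space there are martingales $U_0,\dots,U_T\in[-1,1]$ and $L_0,\dots,L_T\ge0$, with $L_0=1$, such that the variables $g_j=(-1)^{j-1}(L_j-L_{j-1})$ satisfy
\[
\E[g_jU_T]=\gamma\quad\text{for all }j\in[T],\qquad\sum_{j=1}^T\E g_j^2\le\exp(21\gamma T).
\]
\end{lemma}
\begin{proof}
Let $\alpha=\sqrt\gamma\le1/8$ and start at $(U,L)=(0,1)$. Once $L=0$, the pair no longer changes. Otherwise step $j$ has two parts.
\begin{enumerate}
\item Draw a uniform sign $\xi_j$. Replace $(U,L)$ by $\big(U+\alpha\xi_j,\ L(1+(-1)^{j-1}\alpha\xi_j)\big)$.
\item If $j$ is even and now $|U|\ge1/2$, \emph{reset}: go to $(\operatorname{sign}U,\,0)$ with probability $|U|$, and to $(0,\,L/(1-|U|))$ otherwise.
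\end{enumerate}
While $L>0$ we have $|U|\le1/2+2\alpha\le3/4$. Both parts preserve the conditional means of $U$ and $L$, so both sequences are martingales.

Let $\mathbb Q$ be the probability measure with density $L_T$. Under $\mathbb Q$, every reset sends $U$ to $0$, and the signs $\xi_j$ are independent with means $(-1)^{j-1}\alpha$. So each sum $\xi_{2l-1}+\xi_{2l}$ is symmetric. By induction, $U_j$ is symmetric under $\mathbb Q$ for even $j$. Thus $\E[L_jU_j]=\E_{\mathbb Q}U_j$ equals $0$ for even $j$ and $\gamma$ for odd $j$. The first claim follows from
\[
\E[(L_j-L_{j-1})U_T]=\E[L_jU_j]-\E[L_{j-1}U_{j-1}].
\]

For the second claim, consider $L^2(1+12U^2)$. Its conditional mean after the first part of a step is
\[
L^2\big((1+\gamma)(1+12U^2+12\gamma)\pm48\gamma U\big)\le(1+21\gamma)L^2(1+12U^2),
\]
because $48|U|\le7(1+12U^2)$. Its conditional mean after a reset is $L^2/(1-|U|)\le4L^2\le L^2(1+12U^2)$. Hence $\sum_j\E g_j^2\le\E L_T^2\le\exp(21\gamma T)$.
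\end{proof}

\subsection{Two Blocks}

\begin{lemma}\label{lem:two}
Let $\eps\le10^{-3}$ and $n\ge\eps^{-12}$. Put $\gamma=12\eps$ and $T=2\lfloor\ln n/(84\gamma)\rfloor$. There is a finitely supported distribution on instances with two blocks in $[0,1]^{2n}$, $\psi=0$ and optimal value $1$, with the following property. Any algorithm that makes fewer than $T$ queries outputs a feasible point of value at most $1+\eps$ with probability less than $1/100$.
\end{lemma}
\begin{proof}
\emph{The instance.} Take $n$ independent copies of the process in Lemma~\ref{lem:mart}. Collect them in vectors $\bm U_j,\bm L_j,\bm g_j\in\R^n$, and let $\cF_j$ be the history of all copies up to step $j$. Put $\tau=\gamma/(8T)$. Define $a_j(\vv)=\langle\bm g_j,\vv\rangle/n$ for $j\in[T]$, and $a_0(\vv)=\gamma$. For $j\in[T]$, \emph{constraint $j$} is
\[
a_j(\vv)\ge a_{j-1}(\vv)-2\tau.
\]
Let $P_1$ and $P_2$ be the subsets of $[-1,1]^n$ defined by the odd and the even constraints, respectively. The blocks are
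\[
\cX_1=\{\tfrac12(\one+\vv,\one-\vv):\vv\in P_1\},\qquad
\cX_2=\{\tfrac12(\one-\vv',\one+\vv'):\vv'\in P_2\}.
\]
We identify their points with $\vv$ and $\vv'$. The value of a pair is $1+\frac12\|\vv-\vv'\|_\infty$.

By the choice of $T$, each copy has $\sum_j\E g_j^2\le\sqrt n$. Let $\nu=1/(\sqrt n\,\tau^2)$. Using $\eps^{-5}\le n^{5/12}$ and $\ln^3n\le2400n^{1/12}$, we get
\begin{equation}\label{eq:small}
(T+2)\nu\le\frac{128T^3}{\gamma^2\sqrt n}\le\frac{128\ln^3n}{42^3\,12^5\,\eps^5\sqrt n}<10^{-4}.
\end{equation}
Let $\mathcal G$ be the event that $|a_j(\bm U_T)-\gamma|\le\tau$ for all $j$ and $\|\bm L_{T-1}\|_1\le2n$. By Chebyshev's inequality, $\Pr[\mathcal G]\ge1-2\nu$. On $\mathcal G$ we have $\bm U_T\in P_1\cap P_2$, so the optimal value is $1$. The hard distribution is the one conditioned on $\mathcal G$. Until the last step of the proof, probabilities are unconditional.

\emph{Good solutions correlate with the last direction.} Suppose that $\mathcal G$ holds, $\vv\in P_1$, $\vv'\in P_2$ and $\|\vv-\vv'\|_\infty\le2\eps$. Add the odd constraints at $\vv$ and the even constraints at $\vv'$. Since $\bm g_1-\bm g_2+\dots+\bm g_{T-1}=\bm L_{T-1}-\one$, the sum reads
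\[
a_T(\vv')-\gamma+\tfrac1n\langle\bm L_{T-1}-\one,\vv-\vv'\rangle\ge-2T\tau=-\gamma/4.
\]
As $\|\bm L_{T-1}-\one\|_1\le3n$, it follows that
\begin{equation}\label{eq:corr}
a_T(\vv')\ge\tfrac34\gamma-6\eps=\gamma/4>\tau.
\end{equation}

\emph{Later directions stay hidden.} Suppose $\vv\in[-1,1]^n$ is $\cF_t$-measurable and $j>t$. Given $\cF_{j-1}$, the entries of $\bm g_j$ are independent with mean zero. So $\E\,a_j(\vv)^2\le\E g_j^2/n$, and
\begin{equation}\label{eq:hidden}
\Pr\big[\,|a_j(\vv)|>\tau\text{ for some }j>t\,\big]\le\nu.
\end{equation}

We may assume that the algorithm is deterministic, makes exactly $T-1$ queries, and outputs $\vv,\vv'\in[-1,1]^n$. Define a \emph{truncated run}, in which the $t$th query is answered after dropping all constraints $j>t$ from the queried block. If the resulting set is empty, the answer is the point with $\vv=0$.

By induction, the $t$th query of this run is $\cF_{t-1}$-measurable. Its answer is $\cF_{t'}$-measurable, where $t'\in\{t-1,t\}$ has the parity of the queried block. A dropped constraint of that block has $j\ge t'+2$, so it involves only functionals with index greater than $t'$. By~\eqref{eq:hidden}, the answer satisfies all dropped constraints except with probability $\nu$. The output is $\cF_{T-1}$-measurable, so $|a_T(\vv')|\le\tau$ except with probability $\nu$.

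Suppose that $\mathcal G$ holds and none of these $T$ exceptions occurs. Then every truncated answer is the true answer, so the two runs coincide. The output violates~\eqref{eq:corr}, and the algorithm fails. By~\eqref{eq:small}, its success probability given $\mathcal G$ is at most $T\nu/(1-2\nu)<1/100$.
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n=\lfloor m/k\rfloor$. Place $\lfloor k/2\rfloor$ independent instances from Lemma~\ref{lem:two} on disjoint sets of rows. Set all other entries, and any remaining block, to zero. The optimal value is $1$, and a solution of value at most $1+\eps$ solves every pair.

Suppose the algorithm makes at most $\lfloor k/2\rfloor T/4$ queries. Then some fixed pair receives at most $T/4$ queries in expectation. It receives $T$ or more with probability at most $1/4$. Given a two-block instance, embed it as this pair, sample the other pairs, and simulate the algorithm, stopping before its $T$th query to this pair. The simulation succeeds with probability at least $1/4$, which contradicts Lemma~\ref{lem:two}. Finally, $T=\Omega(\eps^{-1}\log(m/k))$.
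\end{proof}

\section{Composite \texorpdfstring{$\ell_{1,\infty}$}{L1inf}-Regression and Its Applications}\label{sec:apps}

In this section we derive the remaining results of the introduction from Theorems~\ref{thm:rand} and~\ref{thm:det}.

\subsection{Algorithm for Composite \texorpdfstring{$\ell_{1,\infty}$}{L1inf}-Regression}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Divide the variables and the objective by $\rho$, so that $\rho=1$. Intersect each block with $[0,1]^m$, which a query can enforce. Add a block $\cX_0=\{t\one:t\in[0,1]\}$ with cost $\psi_0(t\one)=1-t$. A query to this block is an explicit one-dimensional convex problem. Make every row a packing row.

With $t=1-\|\XX^\star\|_{1,\infty}$, the point $\XX^\star$ extends to an admissible point of cost $\cE_{1,\infty}(\XX^\star)$. Conversely, take any point $(t\one,\XX)$ of the block program, with violation $a$. Then $\|\XX\|_{1,\infty}\le1-t+a$, so its cost is at least $\cE_{1,\infty}(\XX)-a$.

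Run either algorithm on the $k+1$ blocks with $\mu=1/m$. Let $(t\one,\XX)$ be the output and $a$ its violation. Since $\sum_e\exp(\eta Kr_e)\ge\exp(\eta Ka)-1$, inequality~\eqref{eq:master} gives
\[
\E\Big[K\big(\cE_{1,\infty}(\XX)-\cE_{1,\infty}(\XX^\star)\big)+\tfrac2m\exp(\eta Ka)-Ka\Big]\le8.
\]
The minimum of $\frac2m\exp(\eta x)-x$ over $x\in\R$ is $\frac1\eta(1-\ln\frac m{2\eta})$, and $1/\eta\ge16$. Therefore
\[
\E\,\cE_{1,\infty}(\XX)-\cE_{1,\infty}(\XX^\star)\le\frac1{\eta K}\ln\frac m{2\eta}.
\]
Take $K=\lceil(\eta\eps)^{-1}\ln(m/(2\eta))\rceil$. The two values of $\eta$ give the two query bounds.
\end{proof}

\subsection{Application: Approximate Directed Multi-Commodity Flows}

\begin{proof}[Proof of Theorem~\ref{thm:mcf}]
For a power of two $\rho$, define
\[
\cX_i=\big\{(f_e/u_e)_{e\in E}:\ 0\le\ff\le\rho\uu,\ \im(\ff)=\beta\dd_i\text{ for some }\beta\in[R_\ell,R_u]\big\}.
\]
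Since $\dd_i\ne0$, $\beta$ is a linear function of $\ff$ on this set. So $\psi_i=v_i(\beta)+\sum_ec_{ei}(f_e)$ is a continuous convex function on $\cX_i$. Under this correspondence $\psi$ is the cost and $\|\XX\|_{1,\infty}$ is the congestion. By tameness, the range of $\psi$ is at most a known $\exp(\Ot(1))$, and this remains true after scaling by $\rho$.

We run Algorithm~\ref{alg:det} with $K$ and $1/\mu$ at most $\poly(m)$. Suppose an admissible point exists. By Theorem~\ref{thm:det}, the costs in every query are $\exp(\Ot(1))$-Lipschitz. They have closed forms, so adding them to the $c_{ei}$ gives tame functions. By Lemma~\ref{lem:acc}, tolerance $\exp(-\Ot(1))$ suffices. Lemma~\ref{lem:flow} thus answers a query with $\Ot(1)$ minimum-cost flows and $\Ot(m)$ time. A query to the extra block $\cX_0$ takes $\Ot(m)$ time by ternary search. The other work in a pass takes $\Ot(mk)$ time.

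(a) For each power of two $\rho\in[\delta/2,2R]$, run the deterministic algorithm of Theorem~\ref{thm:reg} with accuracy $\eps/2$. Abandon the run if a block is empty or a query exceeds the bounds of Theorem~\ref{thm:det}. Return the best output. The smallest such $\rho$ with $\rho\ge\congest(\FF^\star)$ is at most $\max\{2\congest(\FF^\star),\delta\}$. Its run is not abandoned, and its error is at most $\eps\rho/2\le\eps\cdot\congest(\FF^\star)+\delta$.

(b) Take $\rho=1$, make every row a packing row, and apply Theorem~\ref{thm:det} with $\mu=\delta/(6m)$. Inequality~\eqref{eq:master} gives $\psi(\bar\XX)\le\psi(\XX^\star)+\delta$. It also gives $2\mu\exp(\eta Kr_e(\bar\XX))\le\delta+K\Psi$ for every $e$. As $\Psi=\exp(\Ot(1))$, a suitable $K=\Ot(\eps^{-1})$ ensures $r_e(\bar\XX)\le\eps$.

Both parts use $\Ot(\eps^{-1})$ passes in total. Theorem~\ref{thm:wice} gives the running time.
\end{proof}

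\begin{proof}[Proof of Corollary~\ref{cor:mcf}]
If $\dd_i$ can be routed at all, then an acyclic routing of it has congestion at most $\|\dd_i\|_1$. One minimum-cost flow per commodity tests whether it can.

For concurrent MCF, the optimum is $0$ unless every demand can be routed. In that case the least congestion of a routing of all demands lies between $1/(m\|\uu\|_\infty)$ and $R=\sum_i\|\dd_i\|_1$. Apply Theorem~\ref{thm:mcf}(a) with zero costs, $R_\ell=R_u=1$ and $\delta=\eps/(m\|\uu\|_\infty)$. The output has congestion within a factor $1+2\eps$ of the least. Divide it by its congestion.

For maximum weighted MCF, every solution has $\beta_i\le m\|\uu\|_\infty$. The optimum is either $0$ or at least $1/\max_i\|\dd_i\|_1$. Apply Theorem~\ref{thm:mcf}(b) with $c_{ei}=0$, $v_i(\beta)=-w_i\beta$, $R_\ell=0$, $R_u=m\|\uu\|_\infty$ and $\delta=\eps/\max_i\|\dd_i\|_1$. Divide the output by $1+\eps$.

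In both cases we obtain a $(1-2\eps)$-approximation, and it remains to halve $\eps$.
\end{proof}

\subsection{Application: Mixed Packing-Covering Linear Programs}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
A variable that occurs in no packing row can be set large enough to satisfy its covering rows. Remove such variables and rows. For each of the $k$ remaining variables, let $\cX_i$ consist of the vectors $\xx\in[0,1]^m$ for which there is a $t\ge0$ with $x_e=P_{ei}t$ on packing rows and $x_e\le C_{ei}t$ on covering rows. This $t$ is a linear function of $\xx$.

A solution $\bm t^\star$ gives an admissible point: on covering rows take $x^\star_{ei}=C_{ei}t_i^\star/(\bm C\bm t^\star)_e$. Conversely, a point with violation at most $\eps$ gives the required $\bm t$. Run Algorithm~\ref{alg:rand} with $\psi=0$, $\mu=1$ and $K=\lceil16\eps^{-1}\ln(3m^2)\rceil$. By~\eqref{eq:master} and Markov's inequality,
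\[
\Pr[\viol(\bar\XX)>\eps]\le3m\exp(-K\eps/16)\le1/m.
\]

The initialization may return $\ZZ^0=0$. Let $N_i$ be the number of nonzero coefficients of variable $i$. We show that a step that draws $i$ takes $O(N_i)$ time. The expected total is then $O(NK)$.

For fixed $t$, the best entry of the answer on a covering row is $\min\{C_{ei}t,\,1,\,z_{ei}+b_e/h_e\}$. So the query minimizes a convex piecewise quadratic function of $t$ with at most $N_i$ known breakpoints, over an interval. We test the slope at the median breakpoint and discard one side. We then merge the terms that have no breakpoint left into one quadratic, and repeat. This finds an exact minimizer in $O(N_i)$ time.

Rows are updated only when a variable that occurs in them is drawn. Between two such steps $r_e$ is constant, so $\ln(y_eM_e)$ changes linearly. At the end of each step, $M_e$ is the least power of two whose square is at least every value of $y_eM_e$ so far. Hence a row can be brought up to date in $O(1)$ time. The average $\bar\XX$ is accumulated in the same lazy way.
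\end{proof}

\appendix
\section{From Convex to Linear Single-Commodity Flows}\label{sec:flow}

The proof below uses standard ideas: piecewise linear approximation~\cite{HS90}, iterative refinement~\cite{AKPS19}, and a one-dimensional search over $\beta$ as in~\cite{CGS25}.

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Let $B$ be a common tameness bound, and write $c(\ff)=\sum_ec_e(f_e)$. Let $\theta\le\min\{1,\rho\}$ be a power of two with $\log(1/\theta)=\Ot(1)$, to be fixed at the end. A \emph{grid flow} is a flow with entries in $\theta\Z$. Let $\Gamma(\beta)$ be the optimal value for a fixed $\beta$, with $\Gamma(\beta)=\infty$ if no flow is feasible.

\emph{Fixed $\beta\in\theta\Z$.} One solver call finds a feasible grid flow $\ff$ or shows that $\Gamma(\beta)=\infty$. Let $\ff^\circ$ be a cheapest feasible grid flow. By the integrality of flow polytopes, every feasible flow is within $\theta$ on each edge of a feasible grid flow. So $\ff^\circ$ is within $mB\sqrt\theta$ of optimal.

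Let $\hat c_e$ interpolate $c_e$ linearly at $f_e$ and at those points $f_e\pm2^j\theta$, $j\ge0$, that lie in $[0,\rho u_e]$. Let $\hat c_e=\infty$ outside the convex hull of these points. Then $\hat c_e$ is convex and $\hat c_e\ge c_e$. One of the interpolation points lies between the midpoint $(f_e+f_e^\circ)/2$ and $f_e^\circ$. Convexity of $\hat c_e$, followed by convexity of $c_e$, therefore gives
\[
\hat c_e\big((f_e+f_e^\circ)/2\big)\le\big(c_e(f_e)+c_e(f_e^\circ)\big)/2.
\]
Minimizing $\sum_e\hat c_e$ over feasible flows is a linear minimum-cost flow problem. To see this, shift each edge flow by the left end of its domain, and use one parallel edge for each of the $\Ot(1)$ pieces. The slopes are at most $B/\sqrt\theta$ in absolute value. Round them down to multiples of $\theta$. This preserves their order and lowers $\hat c_e$ by at most $\theta\rho u_e$. After scaling, all data are integers with $\Ot(1)$ bits. The solver returns a grid flow $\ff'$ with
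\[
c(\ff')-c(\ff^\circ)\le\tfrac12\big(c(\ff)-c(\ff^\circ)\big)+\theta\rho\|\uu\|_1.
\]
The initial gap is $\exp(\Ot(1))$. So $\Ot(1)$ repetitions give a solution whose value lies in $[\Gamma(\beta),\Gamma(\beta)+\nu]$, where $\nu=mB\sqrt\theta+3\theta\rho\|\uu\|_1$.

\emph{Searching over $\beta$.} The function $\Gamma$ is convex. Given a feasible flow for $\beta$, we can lower $\beta$ by decomposing the flow into paths and cycles and scaling down the paths. So the feasible values of $\beta$, if there are any, form an interval that starts at $R_\ell$. Lowering $\beta$ by at most $\theta$ in this way changes each edge flow by at most $\theta\|\dd\|_1$. Hence restricting $\beta$ to $\theta\Z$ loses at most $(m+1)B\sqrt{\theta\|\dd\|_1}$.

We use ternary search on the grid, starting from $[a,b]=[R_\ell,R_u]$. While $b-a\ge3\theta$, let $w=\theta\lfloor(b-a)/(3\theta)\rfloor$ and estimate $\Gamma$ at $a+w$ and $b-w$. If $b-w$ is infeasible or has the larger estimate, replace $b$ by $b-w$. Otherwise replace $a$ by $a+w$. The two probes are at least $w$ apart. By convexity, each step therefore raises the minimum of $\Gamma$ over the remaining grid points by at most $\nu$. After $\Ot(1)$ steps at most three grid points remain. We return the best solution found for them, or report infeasibility if none is feasible.

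The total error is $\Ot(\nu)+(m+1)B\sqrt{\theta\|\dd\|_1}$. A suitable $\theta=\exp(-\Ot(1))$ makes it smaller than the tolerance.
\end{proof}

\end{document}
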